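\documentclass[a4paper]{scrartcl}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\dist{\textup{dist}}
\def\Div{\textup{div}\,}
\def\Ric{\textup{Ric}}
\def\tr{\textup{tr}}
\def\inte{\textup{int}\,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Uniqueness and fattening for the mean curvature flow of unbounded mean-convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the level set mean curvature flow of unbounded outward minimizing subsets of $\R^N$ whose boundary has bounded curvature. We prove that for $N\le 4$ the flow never fattens, before or after singularities, with no further assumption at infinity. For every $N\ge5$ we exhibit such a set, with connected and strictly mean-convex boundary, which fattens instantly. In this class, the non-fattening theorem for compact mean-convex sets therefore extends to unbounded sets if and only if $N\le4$.
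\end{abstract}

\tableofcontents

\section{Introduction}

We consider sets $E(t)\subset\R^N$ whose boundary moves by mean curvature,
\begin{equation}\label{eq:MCF}
V=-H,
\end{equation}
where $V$ is the outer normal velocity and $H$ is the mean curvature, positive for balls. The level set method of Evans and Spruck~\cite{ES} and of Chen, Giga and Goto~\cite{CGG} associates to a closed set $E$ a largest evolution $E^+(t)$ and a smallest evolution $E^-(t)$, defined for all times. One says that $E$ \emph{fattens} if $E^+(t)\setminus E^-(t)$ has interior points for some $t$. This is the form which non-uniqueness takes for weak solutions of~\eqref{eq:MCF}.

A basic result of the theory is that a \emph{compact} set with $H\ge0$ does not fatten~\cite{ES,W00}. One compares the flow with its translate in time, which by compactness is at positive distance from it. A quantitative form of this comparison is used in~\cite{CN} for strictly outward minimizing sets, and a local form in~\cite{HW20}. For an unbounded set the distance can be zero, and then the avoidance principle (see~\cite{W24}) gives no information.

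Much less is known without compactness. A complete hypersurface with bounded curvature has a smooth evolution for a short time~\cite{EH}, which is unique among evolutions with bounded curvature~\cite{CY}. Uniqueness is known for convex entire graphs~\cite{DS}, and some weak flows which are smooth outside a compact set are treated in~\cite{Mr}. In the other direction, Ilmanen~\cite[Example~7.3]{I92} found a planar set with an evolution which comes in from infinity. Recently Bourni, Burns and Flook~\cite{BBF} constructed smooth flows in higher dimension which start from noncompact hypersurfaces and are compact at positive times. The condition $H\ge0$ alone still allows the complement of $E$ to have thin cusps at infinity, as in Ilmanen's example. The natural condition which excludes them is that $E$ be \emph{outward minimizing}. To our knowledge, it was not known whether such a set can fatten, even for a short time and with bounded initial curvature.

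In this paper we answer this question for boundaries with bounded curvature, and the answer depends on the dimension. \emph{If $N\le4$, an outward minimizing set never fattens} (Theorem~\ref{th:main}). Nothing is assumed on its topology, its ends or the singularities of its flow. \emph{If $N\ge5$, it can fatten instantly} (Theorem~\ref{th:ex}). We also prove, in every dimension, that a mean-convex set with uniform interior and exterior balls does not fatten.

The threshold can be guessed as follows. Far away, $E$ may be a thin layer around a hyperplane. Mean convexity makes its thickness $w$ superharmonic in $\R^{N-1}$, so that $w$ decays at most like $r^{3-N}$. An edge of the layer travels with speed of order $1/w$. It can thus arrive from infinity in finite time only if $\int^\infty r^{3-N}dr<\infty$, that is, if $N\ge5$. The example makes this explicit, and its mechanism is that of~\cite{I92,BBF}.

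The main work is in the positive result, where $N=4$ is borderline and the thin part of $E$ has no prescribed shape. We show that the thickness defines a complete conformal metric on $\partial E$. For this we adapt an argument introduced by Fischer-Colbrie~\cite{FC} for stable minimal surfaces (see also~\cite{SY,CMR}). Completeness provides compact barriers inside $E$, which keep $E^-(t)$ smooth wherever the initial mean curvature is small. There we can push $E^-(t)$ outwards, while elsewhere we translate it in time. The idea of combining these two operations is due to Hershkovits and White~\cite{HW20}.

\smallskip

The paper is organized as follows. In Section~\ref{sec:def} we recall outward minimizing sets and the level set flow, and we introduce the thickness. In Section~\ref{sec:metric} we prove the completeness of the thickness metric. In Section~\ref{sec:uniq} we build the barriers and prove non-fattening. Section~\ref{sec:ex} contains the example.

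\section{Preliminary definitions}\label{sec:def}

\subsection{Outward minimizing sets}

Throughout, $E\subset\R^N$ is the closure of an open set with smooth boundary $\Sigma$, outer normal $\nu$ and second fundamental form $A$. We write $D$ for derivatives in $\R^N$, and $\nabla$, $\Delta$ for derivatives on $\Sigma$. The intrinsic distance is $d$, the intrinsic balls are $\Sigma_r(p)$, and
\[
\Phi(q,y):=q-y\nu(q),\qquad [f]:=|f|+|\nabla f|+|\nabla^2f| .
\]

\begin{definition}
We say that $E$ is \emph{outward minimizing} if $P(E;B)\le P(F;B)$ for every ball $B$ and every $F\supset E$ with $F\setminus E\subset\subset B$, where $P$ is the perimeter. We say that $E$ is \emph{admissible} if $|A|$ is bounded, $H\ge0$, and there is $r>0$ such that the open ball $B_r(p+r\nu(p))$ is disjoint from $E$ for all $p\in\Sigma$.
\end{definition}

Suppose that $|A|$ is bounded. Disjoint sheets which are almost flat are almost parallel. Hence, after a large dilation, the part of $\Sigma$ in any ball $B_{10}(p)$, $p\in\Sigma$, consists of ordered graphs over $T_p\Sigma$, whose first and second derivatives are as small as we wish. The exterior ball condition means that, after a further dilation, no two of these graphs bound a layer of the complement of $E$. For an admissible set we may thus assume that, in coordinates with $p=0$ and $\nu(p)=e_N$,
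\begin{equation}\label{eq:loc}
E\cap B_{10}=\{b(x')\le x_N\le a(x')\}\cap B_{10},
\end{equation}
where either $b\equiv-\infty$, or $b<a$ are two such graphs. Then $\Phi$ is a local diffeomorphism on $\Sigma\times(-1,1)$, and it is injective on $\Sigma\times(-1,0]$.

\begin{lemma}\label{lem:adm}
An outward minimizing set with bounded curvature is admissible.
\end{lemma}

\begin{proof}
The first variation gives $H\ge0$. If the exterior ball condition fails, there are two sheets, over a disk of fixed radius, which bound a layer of the complement of height $v\ge0$, with $|D^2v|\le C$ and $v(0)$ arbitrarily small. Then $v\le C(v(0)+|x'|^2)$. Filling the layer over the disk of radius $r$ lowers the perimeter by at least $cr^{N-1}-Cr^{N-2}(v(0)+r^2)$. This is positive if first $r$ and then $v(0)$ are small, a contradiction.
\end{proof}

\subsection{The level set flow}

Let $u_0$ be the signed distance from $\Sigma$, positive in $E$ and truncated at $\pm1$. Let $u$ be the bounded viscosity solution of
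\begin{equation}\label{eq:ls}
u_t=|Du|\,\Div\frac{Du}{|Du|},\qquad u(\cdot,0)=u_0 .
\end{equation}
We set $E^+(t):=\{u(\cdot,t)\ge0\}$ and $E^-(t):=\{u(\cdot,t)>0\}$.

A family of sets $Z(t)$, closed in space-time, is a \emph{weak set flow} if every smooth compact mean curvature flow which is disjoint from it at some time remains so afterwards. We use the following standard facts (see~\cite{GGIS,I93,HW23}).
\begin{itemize}
\item[(W1)] $Z$ is a weak set flow if and only if $\chi_Z$ is a viscosity subsolution of the equation in~\eqref{eq:ls}. In particular the notion is local. A smoothly moving closed region is a weak set flow if and only if $V\le-H$.
\item[(W2)] For any bounded Lipschitz datum, \eqref{eq:ls} has a unique bounded uniformly continuous solution, which keeps the spatial Lipschitz bound. The sets $\{u\ge c\}$ and $\{u\le c\}$ are weak set flows, and each contains every weak set flow which starts inside it.
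\item[(W3)] Two weak set flows which start at distance $r>0$ remain disjoint. This is (W2) for the datum $\min\{\dist(\cdot,Z(0)),r\}$.
\end{itemize}
We also need an elementary criterion. Let $F$ be smooth, and suppose that on $\{F=0\}$
\begin{equation}\label{eq:crit}
F_t>\tr(\Pi D^2F)\quad\text{for every orthogonal projection $\Pi$ of rank $N-1$ with $\Pi DF=0$.}
\end{equation}
Then $\{F\le0\}$ is a weak set flow. Indeed, at a first contact with a smooth flow, whose tangent projection is $\Pi$, we would have $\Pi DF=0$ and $F_t-\tr(\Pi D^2F)=(\frac{d}{dt}-\Delta)F\le0$.

If $H\ge0$, the constant family $\R^N\setminus\inte E$ is a weak set flow. By (W2) we get $E^-(h)\subset E^-(0)$, and then $E^-(t+h)\subset E^-(t)$, for all $t,h\ge0$.

\subsection{The thickness}

Let $E$ be admissible. The \emph{thickness} $\ell(p)$ is the distance from $p$ to the lower sheet in~\eqref{eq:loc}, with $\ell(p)=+\infty$ if this sheet is absent. It is smooth on $\{\ell<2\}$. We fix a smooth nondecreasing function $w$ of $\ell$ such that
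\[
w=\ell\ \text{ on }\{\ell\le1/2\},\qquad w=1\ \text{ on }\{\ell\ge3/2\},\qquad w\le\ell .
\]
Running the flow for a short time makes $w$ well behaved.

\begin{lemma}\label{lem:short}
Let $E$ be admissible. There is a smooth nonincreasing flow of admissible sets $E(t)$, $0\le t\le t_0$, with $E(0)=E$ and $E^+(t)\subset E(t)$. All derivatives of its second fundamental form are bounded away from $t=0$. Moreover, for each $s\in(0,t_0/2]$ there are constants $C_k$ such that on $\partial E(s)$
\begin{equation}\label{eq:tame}
|\nabla^kw|+|\nabla^kH|\le C_kw\qquad\text{for all }k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By~\cite[Sections~3 and~4]{EH} there is, for a short time, a flow of immersions with bounded curvature and with the stated derivative bounds, and the maximum principle holds on it for bounded functions. In particular $H\ge0$. For $t_0$ small, the sheets in~\eqref{eq:loc} remain almost flat graphs, with $a_t\le0\le b_t$.

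To see that they do not cross, let $\rho$ be the signed distance from the moving lower sheet, positive above it, and let $\ell$ be its restriction to the upper sheet. We have $|\rho_t-\tr D^2\rho|\le C|\rho|$. Since $D^2\rho\,D\rho=0$ and the curvature is small,
\begin{equation}\label{eq:nn}
|D^2\rho(\nu,\nu)|\le|\nabla\ell|^2 .
\end{equation}
Hence $|(\partial_t-\Delta)\ell|\le C(|\ell|+|\nabla\ell|)$ at the points whose initial thickness is less than $2$. Where the initial thickness exceeds $1$ we have $\ell>0$ up to time $t_0$. The weak and strong maximum principles give $\ell>0$ everywhere. The flow is therefore embedded, and it bounds admissible sets $E(t)$.

The same inequality for the distance function shows that $\{\dist(\cdot,E(t))\ge\e e^{Ct}\}$ is a weak set flow, for $C$ large and $\e$ small. By (W2) it is contained in $\{u\le-\e\}$. Hence $E^+(t)\subset E(t)$.

It is enough to prove~\eqref{eq:tame} at a point with $\ell<1/2$. The difference $a-b$ is a positive solution of a linear uniformly parabolic equation with uniformly smooth coefficients on $B_5\times[s/2,2s]$, and it is nonincreasing in time. Harnack's inequality gives
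\[
\sup_{B_4\times[3s/4,s]}(a-b)\le C(a-b)(0,2s)\le C(a-b)(0,s).
\]
By interior estimates, all derivatives of $a-b$ obey the same bound on a smaller cylinder. So does $H$, because $0\le H\le-a_t\le-(a-b)_t$, and so do its derivatives, because $H_t=\Delta H+|A|^2H$. Finally, $\ell/(a-b)$ is close to $1$ and has bounded derivatives.
\end{proof}

We call \emph{regular} a set of the form $E(s)$, $0<s\le t_0/2$. After a shift in time, a regular set is the slice at time $0$ of a smooth mean-convex flow on some interval $[-\tau,\tau]$, with all derivatives of $A$ bounded. By~\eqref{eq:tame}, the values of $w$ on a unit ball of $\Sigma$ are comparable.

\section{The thickness metric}\label{sec:metric}

Let $E$ be regular, and let $d_w$ be the distance on $\Sigma$ defined by the length $\int w\,ds$. This section is the only place in the proof of non-fattening where the dimension is used. We first replace $w$ with a comparable weight whose Laplacian controls the Ricci curvature of $\Sigma$.

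\begin{lemma}\label{lem:omega}
Let $N=4$. There are $\lambda_0>0$ and a smooth function $\omega$ on $\Sigma$, with $C^{-1}w\le\omega\le Cw$ and $|\nabla\omega|\le C\omega$, such that
\[
\Ric(e,e)\ge\frac{\Delta\omega}{\omega}\qquad\text{on $\{w<\lambda_0\}$, for every unit tangent vector $e$.}
\]
\end{lemma}

\begin{proof}
Let $v:=1-e^{-w}$. We work where $w=\ell$ is small, and we set
\[
S:=-\frac{\Delta v}{v},\qquad R:=\frac{|\nabla v|^2}{v^2}.
\]
Both are bounded, by~\eqref{eq:tame}. Let $\rho$ be as in Lemma~\ref{lem:short}. Let $A'$ and $\kappa_i'$ be the second fundamental form and the principal curvatures of the lower sheet at the nearest point. Since $\sum_i\kappa_i'\ge0$,
\[
\tr D^2\rho=-\sum_i\frac{\kappa_i'}{1-\ell\kappa_i'}\le-\frac{\ell}{1+\ell}|A'|^2 .
\]
On the tangent space of $\Sigma$ we have
\begin{equation}\label{eq:hess}
\nabla^2\ell=D^2\rho-(D\rho\cdot\nu)A,\qquad D\rho\cdot\nu=\sqrt{1-|\nabla\ell|^2}=1+O(\ell^2).
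\end{equation}
Taking the trace and using $H\ge0$ and~\eqref{eq:nn}, we get $\Delta\ell\le|\nabla\ell|^2-\ell|A'|^2/(1+\ell)$. As $\Delta v=e^{-\ell}(\Delta\ell-|\nabla\ell|^2)$, it follows that
\[
S\ge\tfrac78|A'|^2\ge0 .
\]

By the Gauss equation, the eigenvalues of $\Ric$ are $\kappa_1(\kappa_2+\kappa_3)$ and its permutations, so $\Ric\ge-|A|^2/\sqrt2$. By~\eqref{eq:hess}, $|A|\le(1+C\ell)(|A'|+|\nabla^2\ell|)$. Since $1/\sqrt2<3/4$, we obtain
\begin{equation}\label{eq:ric}
\Ric\ge-\tfrac34|A'|^2-C|\nabla^2\ell|^2\ge-\tfrac67S-k|\nabla^2v|^2-kv^4R
\end{equation}
for some constant $k$, which we now fix.

To absorb the last two terms we define, on all of $\Sigma$,
\[
\omega:=v\,e^{-j},\qquad j:=v+k|\nabla v|^2 .
\]
The bounds on $\omega$ and $\nabla\omega$ follow from~\eqref{eq:tame}. The function $-\Delta v$ is nonnegative on a unit ball around the point considered, and there it is bounded by $Cv$ together with its Hessian. Hence $|\nabla\Delta v|^2\le Cv\,(-\Delta v)=Cv^2S$, and Bochner's formula yields
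\[
\Delta j\ge-vS+2k|\nabla^2v|^2-Cv^2(S+R).
\]
Moreover $\nabla j=\nabla v+O(v|\nabla v|)$. Therefore
\[
\frac{\Delta\omega}{\omega}=-S-\Delta j-2\frac{\nabla v\cdot\nabla j}{v}+|\nabla j|^2
\le-(1-Cv)S-2k|\nabla^2v|^2-(2v-Cv^2)R .
\]
For $v$ small, this is at most the right-hand side of~\eqref{eq:ric}.
\end{proof}

\begin{proposition}\label{prop:log}
Let $N=4$. For every $\lambda>0$ there is $c_\lambda>0$ such that
\begin{equation}\label{eq:log}
d_w(p,q)\ge c_\lambda\log\big(1+d(p,q)\big)\qquad\text{whenever }w(q)\ge\lambda .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\lambda\le\lambda_0$, and that $p\ne q$ lie in the same component of $\Sigma$. Among the curves from $q$ to the intrinsic sphere of radius $d(p,q)$ around $q$, take one which minimizes $\int\omega\,ds$. It exists because closed intrinsic balls are compact. It suffices to bound its weighted length from below.

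The part of the curve where $w\ge\lambda$ contributes at least $c\lambda$ times its length. The rest is a union of arcs in $\{w<\lambda\}$, each starting at a point where $w=\lambda$. As $L\mapsto\log(1+L)$ is subadditive, we need only show that such an arc, of length $L$, has weighted length at least $c_\lambda\log(1+L)$.

Parametrize the arc by the arclength $s$ of $\Sigma$, let $e$ be its unit tangent, and put $f=\log\omega$. It is a minimizing geodesic for the metric of $\Sigma$ multiplied by $\omega^2$, so $\nabla_ee=\nabla^\perp f$. In dimension three, the Ricci tensor of this conformal metric satisfies
\[
\widetilde{\Ric}(e,e)=\Ric(e,e)-\frac{\Delta\omega}{\omega}-f''+(f')^2+|\nabla^\perp f|^2\ge(f')^2-f'',
\]
by Lemma~\ref{lem:omega}. The second variation of length gives
\[
\int_0^L\big(2(\varphi')^2-\widetilde{\Ric}(e,e)\varphi^2\big)\,\omega^{-1}ds\ge0
\]
for all Lipschitz $\varphi$ which vanish at $0$ and $L$. Taking $\varphi=\omega^{1/2}\psi$ and integrating by parts, the mixed terms cancel and we find
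\[
\int_0^L(f')^2\psi^2ds\le4\int_0^L(\psi')^2ds .
\]
Let $1\le r\le L/2$. Choose $\psi=s$ on $[0,1]$ and $\psi=\sqrt s$ on $[1,r]$, let $\psi$ decrease linearly to $0$ on $[r,2r]$, and extend it by zero. Then $\int_1^rs(f')^2ds\le\log r+8$, and by the Cauchy--Schwarz inequality
\[
|f(r)-f(1)|\le\sqrt{(\log r+8)\log r}\le\log r+4 .
\]
Since $|f'|\le C$ and $\omega(0)\ge c\lambda$, we conclude that $\omega(r)\ge c\lambda/(1+r)$ on $[0,L/2]$. Integrating gives the claim.
\end{proof}

\begin{remark}\label{rem:log}
By~\eqref{eq:log}, closed $d_w$-balls are compact. If $E$ also satisfies a uniform interior ball condition, then $w\equiv1$ after a dilation, and~\eqref{eq:log} holds in every dimension.
\end{remark}

\section{Uniqueness of the flow}\label{sec:uniq}

In the next two lemmas $E$ is regular and satisfies~\eqref{eq:log}, and $N$ is arbitrary. In the coordinates $\Phi$, a graph $\{y=g(q,t)\}$ moves by mean curvature if and only if $g_t=Q(g)$. For $[g]\le1/2$, the operator $Q$ is quasilinear and uniformly elliptic, with uniformly smooth coefficients, and
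\begin{equation}\label{eq:Q}
Q(g)=H+\mathcal Lg+O([g]^2),\qquad\mathcal L:=\Delta+|A|^2 .
\end{equation}

\subsection{An inner barrier}

Near a point where $H$ is small we place inside $E$ a compact layer, whose edge recedes with speed of order $1/w$.

\begin{lemma}\label{lem:barrier}
Given $T>0$ and $\theta\in(0,1/10)$, there is $\eta>0$ with the following property. If $H(p)\le\eta$, there are a compact weak set flow $W(t)$ on $[0,T]$, with $W(0)\subset\inte E$, and a smooth function $m>0$, such that
\[
[m]\le\theta\quad\text{and}\quad\Phi(q,m(q,t))\in W(t)\qquad\text{on }\Sigma_3(p)\times[0,T].
\]
\end{lemma}

\begin{proof}
\textit{Step 1: the middle of the layer.} Let $\gamma$ and $\zeta$ be the bounded solutions on $\Sigma\times[0,T]$ of
\[
\gamma_t=\mathcal L\gamma+H,\quad\gamma(\cdot,0)=0,\qquad\zeta_t=\mathcal L\zeta,\quad\zeta(\cdot,0)=w .
\]
Then $\gamma\ge0$ and $\zeta>0$. By~\eqref{eq:tame}, comparison with $e^{Ct}w$ and Schauder estimates give
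\[
[\gamma]+[\zeta]\le C_Tw .
\]

We claim that, given $\Lambda',\delta>0$, we have $[\gamma]\le\delta$ on $\{d_w(p,\cdot)\le\Lambda'\}\times[0,T]$ if $H(p)$ is small enough. This is clear where $w<\delta/C_T$. By~\eqref{eq:log}, the remaining points lie at an intrinsic distance from $p$ which is bounded independently of $p$. Now let $H(p_i)\to0$, and pass to a pointed limit of the smooth flows on $[-\tau,\tau]$. By the strong maximum principle the limit has $H\equiv0$ at time $0$. The limit of $\gamma$ is then a bounded solution of $\gamma_t=\mathcal L\gamma$ with zero datum, so it vanishes. This proves the claim.

We set $m:=\gamma+\beta\zeta$, with $\beta>0$ small to be chosen. Wherever $[\gamma]\le\beta^2$ we have
\begin{equation}\label{eq:m}
[m]^2\le C_T'\beta^2w .
\end{equation}

\smallskip\noindent\textit{Step 2: the layer.} We work on the component of $\Sigma$ which contains $p$. Smoothing $d_w(p,\cdot)$ with a partition of unity at unit scale, we get a function $\varphi$ such that
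\[
|\varphi-d_w(p,\cdot)|\le C_1,\qquad|\nabla\varphi|+|\nabla^2\varphi|\le C_1w .
\]
For constants $L,M$ to be chosen, and $\Lambda:=MT+C_1+4$, define
\[
\sigma:=\frac{\Lambda-Mt-\varphi}{w^2},\qquad h:=1-e^{-\sigma},\qquad\mu(t):=\frac{\beta^2}{4}e^{-Lt},\qquad Y:=\mu w^2h,
\]
\[
\xi:=y-m,\qquad F:=\xi^2-Y,\qquad W(t):=\Phi\big(\{F(\cdot,t)\le0\}\big).
\]
The set $\{F\le0\}$ lies over $\{\sigma\ge0\}\subset\{d_w(p,\cdot)\le\Lambda+C_1\}$, so it is compact. At $t=0$ it is contained in $\{\beta w/2\le y\le3\beta w/2\}$, so $W(0)\subset\inte E$. On $\Sigma_3(p)\times[0,T]$ we have $\sigma>0$, so $W$ contains the graph of $m$.

It remains to verify~\eqref{eq:crit} on $\{F=0\}$. We do so in local coordinates $\Phi$. The argument proving~\eqref{eq:crit} is local, so it does not matter whether $\Phi$ is injective.

\smallskip\noindent\textit{Step 3: the differential inequality.} Assume for now that $[m]\le\theta$ and $\beta\le\theta$. The constants $C$ and $C_2$ below do not depend on $T,\beta,L,M$. On $\{\sigma\ge0\}$ we have $|\nabla\sigma|+|\nabla^2\sigma|\le C(\sigma+1/w)$ and $(\sigma+\sigma^2)e^{-\sigma}\le Ch$. Hence
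\[
|DY|\le C\mu(w^2h+we^{-\sigma}),\quad|D^2Y|\le C\mu(w^2h+e^{-\sigma}),\quad-Y_t=\mu(Lw^2h+Me^{-\sigma}).
\]
Let $\Pi$ be as in~\eqref{eq:crit}, so that $2\xi\,\Pi D\xi=\Pi DY$. If $\sigma\ge1$ we use $|\Pi D\xi|^2\le|DY|^2/(4Y)$, and if $\sigma\le1$ we use $|D\xi|^2\le2$. In both cases
\[
|\Pi D\xi|^2\le C(\mu w^2h+e^{-\sigma}).
\]
Let $\Pi_0$ be the projection orthogonal to $D\xi$. Then $|\Pi-\Pi_0|\le C|\Pi D\xi|$. The level sets of $\xi$ are the graphs of $m+\text{const}$, and $m_t=\mathcal Lm+H$. By~\eqref{eq:Q}, $|\xi_t-\tr(\Pi_0D^2\xi)|\le C(|\xi|+[m]^2)$. Since $\xi^2=Y=\mu w^2h$, we obtain
\begin{align*}
F_t-\tr(\Pi D^2F)&=2\xi\big(\xi_t-\tr(\Pi D^2\xi)\big)-2|\Pi D\xi|^2-Y_t+\tr(\Pi D^2Y)\\
&\ge\mu(Lw^2h+Me^{-\sigma})-C_2\big(\mu w^2h+e^{-\sigma}+[m]^4\big).
\end{align*}

We now choose the constants, in this order. Let $L:=C_2+2$. Take $\beta\le\theta$ so small that~\eqref{eq:m} implies $[m]\le\theta$ and $C_2[m]^4\le\mu(T)w^2$. Let $M:=(C_2+2)/\mu(T)$, which fixes $\Lambda$. Finally, by Step~1, take $\eta$ so small that $[\gamma]\le\beta^2$ on $\{\sigma\ge0\}$. As $\mu(T)w^2\le\mu w^2h+e^{-\sigma}$, the last line is at least $\mu w^2h+e^{-\sigma}>0$.
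\end{proof}

\subsection{Regularity where the mean curvature is small}

We use two known results. First, let $K$ be a compact smooth set with $H\ge0$. Then $K^-(t)=\inte K^+(t)$, and the boundaries $\partial K^+(t)$ form the space-time support of an integral Brakke flow which starts from $\partial K$ with multiplicity one~\cite[Sections~3 and~5]{W00}. Second, if integral Brakke flows converge in an open set of space-time to a smooth flow of multiplicity one, then on compact subsets they are eventually smooth and converge smoothly~\cite{Br,KT,To}.

\begin{lemma}\label{lem:static}
Given $T>0$, there are $\eta>0$ and a smooth function $g$ on $U\times[0,T]$, where $U:=\bigcup_{H(p)\le\eta}\Sigma_1(p)$, with the following properties.
\begin{itemize}
\item[(i)] $g(\cdot,0)=0$, $g_t=Q(g)\ge0$, $[g]\le1/10$, and the derivatives of $g$ up to order four are bounded.
\item[(ii)] $\Phi$ is injective on $\mathcal C(t):=\{(q,y):q\in U,\ -1/2<y\le g(q,t)\}$.
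\item[(iii)] In a space-time neighborhood of $\mathcal C$, one has $\Phi(q,y)\notin E^-(t)$ if and only if $y\le g(q,t)$.
\end{itemize}
\end{lemma}

\begin{proof}
Rounding the edge of $E\cap B_R$, for large generic $R$, we obtain an increasing sequence of compact smooth mean-convex sets $K\subset E$ which agree with $E$ on larger and larger balls. We have
\begin{equation}\label{eq:union}
E^-(t)=\bigcup_KK^-(t).
\end{equation}
Indeed, $K^-\subset E^-$ by (W2). Conversely, the decreasing intersection of the complements of the sets $K^-$ is a weak set flow starting from $\R^N\setminus\inte E$, so it is contained in $\{u\le0\}$.

Apply Lemma~\ref{lem:barrier} on $[0,T+1]$, with $\theta$ to be chosen and $\eta\le\theta$. Let $H(p)\le\eta$, and let $K$ be so large that $W(0)\subset\inte K$. Then $W(t)\subset K^-(t)$, so $\partial K^+(t)$ never meets the graph of $m$. The part of $\partial K^+(t)$ with $y<m$ is therefore, by itself, an integral Brakke flow in the tube $\Phi(\Sigma_3(p)\times(-1,1))$. It lies in $\{0\le y\le\theta\}$. It meets every normal segment, since the segment starts outside $E$ and reaches $K^-(t)$. We extend it to $t\in[-\tau,0]$ by the smooth flow of the sheet through $p$.

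We claim that, for $\theta$ small independently of $p$ and of the large set $K$, this flow is a graph $\{y=g_K\}$ over $\Sigma_2(p)\times[0,T]$, with $C^5$ norm as small as we wish. Consider a sequence of such flows with $\theta\to0$, translated so that $p=0$. Their masses are uniformly bounded, by~\eqref{eq:loc} and Brakke's local area estimate for the flow of $K$. So a subsequence converges to an integral Brakke flow~\cite[Section~7]{I94}, and the supports converge too. By the strong maximum principle, the smooth sheets converge for $t\le0$ to a static minimal disk $\Gamma$. The limit flow is supported in $\Gamma$ at all times.

For almost every time, the mean curvature vector of the limit is normal to $\Gamma$~\cite[Chapter~5]{Br}. By the constancy theorem, the limit is then $\Gamma$ with a constant integer multiplicity. Brakke's inequality shows that the multiplicity is nonincreasing. It equals $1$ for $t<0$, and it cannot drop to $0$ before $T+1$, because the supports meet every normal segment. The claim follows from the regularity theorem quoted above.

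Thus, in the region $\{-1<y<m\}$ over $\Sigma_2(p)$, we have $K^-(t)=\{y>g_K\}$. The functions $g_K$ decrease with $K$ to a solution $g$ of $g_t=Q(g)$ with the same bounds. By~\eqref{eq:union}, $E^-(t)=\{y>g\}$ in this region. In particular $g$ does not depend on $p$, and $g_t\ge0$ because $E^-(t)$ is nonincreasing. This proves (i) and (iii).

For (ii), note that $\Phi(q,y)\in E$ for $0\le y\le m$, by~\eqref{eq:loc}. If two distinct points $(q,y)$, $(q',y')$ of $\mathcal C(t)$ had the same image, then $y,y'\in[0,1/10]$, and $q,q'$ would lie on opposite sheets. The two normal segments would join $q$ to $q'$ without meeting $E^-(t)$. This is impossible, since the graph of $m$ lies in $E^-(t)$ and separates the two sheets.
\end{proof}

\subsection{Absence of fattening}

We can now prove the main result.

\begin{theorem}\label{th:main}
Let $N\le4$, and let $E\subset\R^N$ be an outward minimizing set whose boundary is smooth with bounded second fundamental form. Then
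\begin{equation}\label{eq:main}
E^+(t_2)\subset\overline{E^-(t_1)}\qquad\text{for all }0\le t_1<t_2,
\end{equation}
and $E^+(t)\setminus E^-(t)$ has empty interior for every $t\ge0$.

The same holds for every admissible set if $N\le4$, and in any dimension for admissible sets which satisfy a uniform interior ball condition.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:adm} it is enough to consider admissible sets. The case $N<4$ reduces to $N=4$ by taking $E\times\R^{4-N}$. We may also assume that $E$ is regular. Indeed, for $\tilde E:=E(s)$, Lemma~\ref{lem:short} and (W2) give $E^+(s+t)\subset\tilde E^+(t)$ and $\tilde E^-(t)\subset E^-(t)$. So~\eqref{eq:main} for $E$ follows from~\eqref{eq:main} for $\tilde E$, with $s<t_2-t_1$. By Proposition~\ref{prop:log} or Remark~\ref{rem:log}, inequality~\eqref{eq:log} now holds.

Let $\eta$, $U$ and $g$ be given by Lemma~\ref{lem:static} with $T=t_2$. Fix $s\in(0,\tau]$ and $\delta\in(0,1)$ such that $(1-\delta)(t_2-s)>t_1$, and write $t':=(1-\delta)t$. Let $\chi\in[0,1]$ be a smooth function of $H$, equal to $1$ on $\{H\le\eta/4\}$ and to $0$ on $\{H\ge\eta/2\}$. Its derivatives are bounded.

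\smallskip\noindent\textit{Step 1: a strict speed.} There is $c_0>0$ such that
\begin{equation}\label{eq:speed}
g_t\ge c_0\qquad\text{on }\{\eta/4\le H\le\eta/2\}\times[0,T].
\end{equation}
Indeed, around a point $p$ of this set, $g_t$ is a nonnegative solution of a linear uniformly parabolic equation with bounded coefficients on $\Sigma_1(p)\times[0,T]$. Initially $g_t=H\ge\eta/8$ on a ball of radius $c\eta$ around $p$. Harnack's inequality gives~\eqref{eq:speed}.

\smallskip\noindent\textit{Step 2: a perturbed flow.} For $\e>0$ small, define
\[
G(q,t):=g(q,t')-\e e^{Lt}\chi(q),
\]
\[
Z(t):=\big(\R^N\setminus E^-(t')\big)\setminus\Phi\big(\{(q,y):q\in U,\ G(q,t)<y\le g(q,t')\}\big).
\]
We claim that $Z$ is a weak set flow on $[0,T]$. We have
\[
G_t-Q(G)\le-\delta g_t+\e e^{Lt}\big(C_0[\chi]-L\chi\big),
\]
and we take $L=C_0$. Where $\chi$ is locally constant, the right-hand side is nonpositive because $g_t\ge0$. Elsewhere it is negative for $\e$ small, by~\eqref{eq:speed}. By Lemma~\ref{lem:static}~(ii) and~(iii), near a point of $\Phi(\mathcal C(t'))$ the set $Z$ is the smooth region $\{y\le G\}$. By (W1), it is a weak set flow there.

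The removed set is contained in a closed subset of $\Phi(\mathcal C)$. Near any other point, $Z$ thus agrees with $\R^N\setminus E^-(t')$, a weak set flow run at reduced speed. Its characteristic function is nondecreasing in time, so a test function $\psi$ touching it from above has $\psi_t\ge0$. Then $\psi_t\le\psi_t/(1-\delta)$, and the subsolution inequality is preserved. The claim follows from (W1).

\smallskip\noindent\textit{Step 3: comparison.} The sets $Z(0)$ and $E^+(s)\subset E(s)$ are at positive distance. Indeed, let $z\in Z(0)$ satisfy $\dist(z,E)<\e$, and let $q$ be its projection on $E$. Then $\e\chi(q)\le|z-q|<\e$, so $H(q)\ge\eta/4$. As the smooth flow has uniform bounds, $q$ is at distance at least $c(\eta,s)>0$ from $E(s)$. Since $\dist(z,E(s))\ge|z-q|$, the distance of $z$ from $E(s)$ is at least $c(\eta,s)/2$.

By (W3), $E^+(s+t)$ is disjoint from $Z(t)$. It therefore lies within distance $\e e^{LT}$ of $E^-(t')$. Taking $t=t_2-s$ and letting $\e\to0$, we obtain~\eqref{eq:main}.

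Finally, let $x$ be an interior point of $E^+(t)$. Comparison with a shrinking ball gives $x\in E^+(t_2)$ for some $t_2>t$. By~\eqref{eq:main}, $x\in\overline{E^-(t)}$. So $E^+(t)\setminus E^-(t)$ has no interior point.
\end{proof}

\begin{remark}
The curvature bound is imposed on the initial set only. We do not know whether it can be removed for outward minimizing sets with $N\le4$.
\end{remark}

\section{An example in dimension five}\label{sec:ex}

We write points of $\R^5$ as $(x,z)\in\R^4\times\R$, and $r=|x|$.

\begin{theorem}\label{th:ex}
For $\e>0$ small enough, the set
\[
E:=\big\{(x,z):\ r^4z^2\le\e^2(r-1)\big\}
\]
is outward minimizing. Its boundary is smooth and connected, has $H>0$, and all derivatives of $A$ are bounded. The set $E^-(t)$ is bounded for every $t>0$, while $E^+(t)$ has unbounded interior for $0\le t\le\e^2/530$. In particular $E$ fattens instantly, and so does the outward minimizing set $E\times\R^{N-5}$ for every $N\ge5$.
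\end{theorem}

\begin{proof}
The boundary is a regular level set, diffeomorphic to $S^3\times\R$. It consists of the graphs $z=\pm a(r)$, where $a=\e r^{-2}\sqrt{r-1}$, and the curvature bounds are clear.

\smallskip\noindent\textit{Step 1: mean curvature.} We compute
\[
a'=\frac{\e(4-3r)}{2r^3\sqrt{r-1}},\qquad J:=-a''-\frac{3a'}{r}=\frac{\e(3r-2)}{4r^3(r-1)^{3/2}} .
\]
Hence $|a'|^3+a(a')^2+a(a')^4\le C\e^2J$ on $(1,\infty)$. With $v:=\sqrt{1+(a')^2}$ we have $Hv^3=J-3(a')^3/r$ and $v^3(v-1)\le(a')^2+(a')^4$. For $\e$ small, it follows that
\begin{equation}\label{eq:H}
H>8\pi a(v-1)\ge0\qquad\text{for }r>1 .
\end{equation}
At $r=1$ we have $H=2/\e^2-3>0$.

\smallskip\noindent\textit{Step 2: outward minimality.} We use a calibration, as in~\cite[Section~2.1]{CN}. Extend the normal $\nu=(e_z-a'e_r)/v$ of the upper graph vertically. On $\{r>1,\ z\ge a\}$ set
\[
X:=\lambda\nu+(1-\lambda)e_z,\qquad\lambda:=e^{-4\pi(z^2-a^2)},
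\]
and define $X$ by reflection on $\{r>1,\ z\le-a\}$. Then $|X|\le1$ and $X=\nu$ on $\partial E$. By~\eqref{eq:H},
\[
\Div X=\lambda H-8\pi\lambda\Big(\frac{a(a')^2}{v}-z\Big(1-\frac1v\Big)\Big)\ge\lambda\big(H-8\pi a(v-1)\big)\ge0 .
\]
On $\{r<1\}$ set
\[
X:=\big(-e^{-4\pi z^2}x,\ \zeta(z)\big),\qquad\zeta(z):=4\int_0^ze^{-4\pi s^2}ds .
\]
Here $\Div X=0$. Enclosing the square $[0,|z|]^2$ in a quarter disk of radius $\sqrt2|z|$ gives $\zeta^2\le1-e^{-8\pi z^2}$, so $|X|\le1$. The radial components of $X$ on the two sides of $\{r=1\}$ agree. For a competitor $F\supset E$, which by approximation we may take piecewise smooth, the divergence theorem gives
\[
P(F;B)-P(E;B)\ge\int_{F\setminus E}\Div X\ge0 .
\]
The same field works for $E\times\R^{N-5}$.

\smallskip\noindent\textit{Step 3: the smallest evolution.} Let $f$ be a function of $(r,z)$, let $n=Df/|Df|$, and let $\Pi$ be the projection orthogonal to $n$. If $f_{rz}=0$, then
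\begin{equation}\label{eq:rot}
\tr(\Pi D^2f)=f_{rr}n_z^2+f_{zz}n_r^2+\frac{3f_r}{r}.
\end{equation}
Take $\Theta:=4\e r^{-1/2}-z^2$. On $E$ we have $|z|\le\e r^{-3/2}$, so $\Theta>0$ and $n_r^2\ge1/2$. By~\eqref{eq:rot},
\[
\tr(\Pi D^2\Theta)\le3\e r^{-5/2}-1-6\e r^{-5/2}<-1 .
\]
So $\Theta-t$ satisfies~\eqref{eq:crit} in $E$. Since $\R^5\setminus\inte E$ is a weak set flow, so is its union with $E\cap\{\Theta\le t\}$. By (W2),
\[
E^-(t)\subset E\cap\{\Theta>t\}\subset E\cap\{r<16\e^2/t^2\}.
\]

\smallskip\noindent\textit{Step 4: the largest evolution.} Let $M:=530/\e^2$ and $\rho:=1+Mt$, with $t\le1/M$. Set $F:=z^2-Y$, where $Y:=\e^2(r-\rho)/r^4$. For $r\ge\rho$ we have $|Y_r|\le3\e^2r^{-4}$ and $Y_{rr}\ge-8\e^2r^{-5}$. On $\{F=0\}$,
\[
n_r^2=\frac{Y_r^2}{Y_r^2+4Y}\le\frac{256}{r^4}.
\]
This is trivial for $r\le4$, and it follows from $Y\ge\e^2/(2r^3)$ for $r\ge4$. By~\eqref{eq:rot},
\[
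\tr(\Pi D^2F)\le\frac{512+17\e^2}{r^4}<\frac{M\e^2}{r^4}=F_t .
\]
Thus $\{F\le0\}$ is a weak set flow starting from $E$, and
\[
E^+(t)\supset\big\{r^4z^2\le\e^2(r-1-Mt)\big\}.
\]
This set has unbounded interior. The statement on $E\times\R^{N-5}$ follows, because the solution of~\eqref{eq:ls} does not depend on the additional variables.
\end{proof}

\end{document}
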